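\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\def\h{\hat{h}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\DD{{\mathfrak D}}
\def\M{{\mathcal M}}
\def\E{{\mathcal E}}
\def\e{{\bf e}}
\def\eps{\varepsilon}
\def\dia#1{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{\widehat{vol}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Torsion Points of Large Prime Order]{Heights of Elliptic Curves with \\ a Torsion Point of Large Prime Order}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Suppose that an elliptic curve over a number field of degree $d$ has a rational point of prime order $p\gg d^{1+\eps}$. We prove that the height $h$ of its $j$-invariant satisfies $p^2/d\ll h\ll d^3/p^{1-\eps}$. Hence the bound $p\ll d^{1+\eps}$, whose exponent is best possible, holds for every curve whose height is not between $d$ and $d^2$, and $p\ll d^{4/3+\eps}$ holds for all curves. Nothing is assumed about the Szpiro ratio or the reduction of the curve.
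\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over a number field $k$ of degree $d$, and suppose that $E(k)$ contains a point $P$ of prime order $p$. Merel \cite{Merel} proved that $p$ is bounded in terms of $d$; another proof was given recently by Yap \cite{Yap}. The best general bound in the literature is Oesterl\'e's $p\leq(3^{d/2}+1)^2$, for which see \cite{DKSS}. The truth is expected to be linear in $d$. Curves with $j=0$ attain $p=3d+1$ whenever this number is prime, and Derickx-Stoll \cite{DS} deduce $p\leq 3d+1$ for large $d$ from conjectures on the ranks of newforms.

The known polynomial bounds depend on the curve. Hindry-Silverman \cite{HS} proved $p\ll d\log 2d$ when $j_E$ is integral. Petsche \cite{Petsche} extended this to $p\ll d\sigma^2\log(2d\sigma^2)$, where $\sigma$ is the Szpiro ratio. The transcendence methods of Masser \cite{Masser} and David \cite{David} give bounds which are polynomial in $d$ and in the absolute logarithmic height $h=h(j_E)$. All of these become useless when the curve is very degenerate. Our main result shows that a curve which violates the expected bound has its height confined to a narrow range.

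\begin{thm}\label{main}
For each $\eps>0$ there is a constant $c=c(\eps)$ with the following property. If $E(k)$ has a point of prime order $p>c\,d^{1+\eps}$, then
\begin{equation}\label{window}
c^{-1}\,\frac{p^2}{d}\;\leq\; h(j_E)\;\leq\; c\,\frac{d^3}{p^{1-\eps}}.
\end{equation}
\end{thm}

The lower bound follows quickly from the method of \cite{HS} and \cite{Petsche}, and nearly all of the paper concerns the upper bound. Together they have the following consequences.

\begin{thm}\label{torsion}
Let $E(k)$ have a point of prime order $p$, and let $\eps>0$.
\begin{enumerate}
\item[(a)] If $h(j_E)\leq d$ or $h(j_E)\geq d^2$, then $p\ll_\eps d^{1+\eps}$.
\item[(b)] In all cases $p\ll_\eps d^{4/3+\eps}$.
\end{enumerate}
\end{thm}

This falls short of the full conjecture in two ways. We do not obtain the exponent $1+\eps$ for heights between $d$ and $d^2$, and we treat only points of prime order.

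\medskip

Here is an outline of the proof. The pair $(E,P)$ gives a point $x$ on $X=X_1(p)$. Let $D$ be the sum of its conjugates, viewed in the Jacobian. We estimate the N\'eron-Tate height $\h(D)$ in two ways. Kato's theorem \cite{Kato} makes $D$ torsion in the winding quotient, and we deduce that $\h(D)$ is much smaller than $dh$. On the other hand, when $h$ is large the conjugates of $x$ are too close to orthogonal for so much cancellation to occur.

Both steps use one inequality, Proposition~\ref{pairs}, for Vojta divisors on $X\times X$ twisted by Hecke operators. It says that if such a divisor has negative height on the pairs of conjugates, then its lattice of sections has large covolume. The inequality gains from two sources. The diamond operators multiply the number of pairs by about $p$. Moreover, when $\h(D)$ is small the normal bundle of the set of pairs has small arithmetic degree, so that jets of high order cost little.

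The winding quotient was introduced by Merel, following Mazur and Kamienny. Parent \cite{Parent} used it to bound the heights of quadratic points on $X_0(p)$, and this is the closest precedent for (\ref{window}). Playing an upper height bound against a lower one is the strategy of Bilu-Parent \cite{BP}. The divisors come from Mumford \cite{Mumford} and Vojta \cite{Vojta}, and the determinant in Proposition~\ref{pairs} is an instance of the slope method \cite{Bost}. Lemma~\ref{minima} extends Zhang's theorem on successive minima \cite{Zhang} to metrics which are semipositive only along fibres. Lemma~\ref{operator} uses a M\"obius mollifier; compare VanderKam's analytic treatment of the winding element \cite{VanderKam}. Lemma~\ref{nef} adapts an idea of Edixhoven \cite{Edixhoven}.

\section{The Modular Curve and its Jacobian}\label{notation}

From now on $p$ is a large prime. Constants implied by $\ll$ and $O$ are absolute. We write $A\lesssim B$ if $A\leq C_\eps p^\eps B$ for every $\eps>0$.

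The curve $X=X_1(p)$ over $\Q$ has genus $g\sim p^2/24$, and $j:X\to\mathbb P^1$ has degree $V=(p^2-1)/2$. There are $p-1$ cusps, of widths $1$ and $p$. The group $\DD=(\Z/p\Z)^\times/\{\pm1\}$, of order $n=(p-1)/2$, acts by the diamond operators $\dia a$. An element $a\neq1$ can have fixed points only if its order is $2$ or $3$, and these lie over $j=0,1728$. For $I\subseteq\DD$ put $t_I=\sum_{a\in I}\dia a$, and for a subgroup $H$ put $\Pi_H=t_H/|H|$. When $H$ is the subgroup of squares we write simply $\Pi$.

By the Manin-Drinfeld theorem all cusps have the same class $F$ in $\mathrm{Pic}(X)\otimes\Q$, and the canonical class is $(2g-2)F$. We send a divisor $D$ to $D-(\deg D)F$ in $J\otimes\Q$, where $J$ is the Jacobian. Let $\dia{\ ,\ }$ be the absolute N\'eron-Tate pairing, normalized as minus the arithmetic intersection pairing, and put $\h(D)=\dia{D,D}$.

Let $\T\subset\mathrm{End}(J)\otimes\Q$ be the Hecke algebra. The newforms $f=\sum a_l(f)\e(lz)$, where $\e(z)=e^{2\pi iz}$, are a basis of $S_2(\Gamma_1(p))$, and none has complex multiplication. We denote the character of $f$ by $\chi_f$, and we identify $\T\otimes\R$ with the functions $f\mapsto t(f)$ satisfying $t(\bar f)=\overline{t(f)}$. We use Deligne's bound for $a_l(f)$, and the estimate
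\begin{equation}\label{petersson}
p^2\lesssim (f,f)=\int_{X(\C)}|f|^2\,dx\,dy\lesssim p^2,
\end{equation}
in which the lower bound is due to Hoffstein-Lockhart \cite{HL}. By \cite{Kato}, Cor.~14.3, the $f$-component of $J(\Q)\otimes\C$ is zero if $L(f,1)\neq0$.

For $t\in\mathrm{End}(J_\C)\otimes\R$ let $\Tr t$ be its trace on $H_1(X,\R)$, let $t^*$ be its Rosati adjoint, and put $\|t\|^2=\Tr(tt^*)/2g$. A curve $C$ on $Y=X\times X$ has degrees $d_1,d_2$ under the projections $\pi_1,\pi_2$, and it induces an endomorphism $[C]$ of $J$. We put $\deg C=d_1+d_2$. Recall that
\begin{equation}\label{weil}
C\cdot C'=d_1d_2'+d_2d_1'-\Tr([C][C']^*).
\end{equation}

\medskip

We need three adelic $\Q$-line bundles in the sense of \cite{Zhang}. The first is $\bar F=V^{-1}j^*\mathcal O(1)$, with the metrics defining the Weil height. It is nef, $\bar F^2=0$, and its height function is $h(j)/V$. Let $\omega_v$ be its curvature at a place $v$ of $\Q$, and put $\bar F_Y=\pi_1^*\bar F+\pi_2^*\bar F$. The other two are attached to $t\in\T$, and are pulled back from canonically metrized bundles on $J\times J$ and $J$. They are $\bar P_t$ on $Y$, with height $\dia{x,ty}$, and the nef bundle $\bar\theta_t$ on $X$, with height $\h(tx)$ and degree $\Tr(tt^*)$. We have $P_t\cdot C=\Tr(t[C])$ and $P_t^2=-\Tr(tt^*)$. The bundle $\bar P_t$ is flat on the fibres of both projections, and the projection formula gives
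\begin{equation}\label{cube}
\bar F_Y\bar P_t^2=-2\,\bar\theta_t\bar F,\qquad (\alpha\bar F_Y+\bar P_t)^3=\bar P_t^3-6\alpha\,\bar\theta_t\bar F .
\end{equation}

The graph $\Delta_a=\{(\dia ay,y)\}$ has class $F_Y-P_{\dia a}$, and we metrize it as $\bar\Delta_a=\bar F_Y-\bar P_{\dia a}$. The diagonal $\Delta=\Delta_1$ then has at each place a symmetric Green's function $G_v(x,y)$. It is the potential of $\delta_y-\omega_v$, normalized by $\int G_v(x,y)\,d\omega_v(x)=0$.

At a finite place let $\Sigma_v$ be the skeleton of the Berkovich curve $X_v^{\rm an}$ over $\C_v$. For $v\neq p$ it is a point. For $v=p$ it consists of two vertices, the Igusa curves, joined by edges of length $O(p^{-1}\log p)$; see \cite{KM}, \S13.11. We have $|j|_v\leq1$ on $\Sigma_v$, and $\Sigma_v$ carries the curvature of $\bar F$ and $\bar\theta_t$. The complement of $\Sigma_v$ is a disjoint union of open unit discs. On a product of such discs each of our bundles has a trivializing section of norm one. If $r$ is the retraction to $\Sigma_v$, then as in \cite{ZhangII}
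\begin{equation}\label{finitegreen}
G_v(x,y)=g_v(r(x),r(y))+i_v(x,y).
\end{equation}
Here $i_v=-\log|z(x)-z(y)|_v$ if $x,y$ lie in one disc with coordinate $z$, and $i_v=0$ otherwise. We have $g_v=0$ for $v\neq p$, and $|g_p|\ll p^{-1}\log p$ by the bound on the diameter of $\Sigma_p$.

At every place $c_1(\bar P_t)^2$ is a nonpositive measure. At infinity this holds because $c_1(\bar P_t)$ involves only $dz_1\wedge d\bar z_2$ and its conjugate. At a finite place it follows from the description of canonical measures in \cite{Gubler}, \S6, since the tropical part of the metric is bilinear. On a square of $\Sigma_v\times\Sigma_v$ the density is a positive multiple of the Hessian determinant of a bilinear form. There is no mass on an edge, since the form is linear along it. The mass at a vertex is the self-intersection, on a product of two curves, of a class orthogonal to both fibres.

At infinity we fix for each $x\in X(\C)$ a coordinate $z_x$ mapping a neighbourhood $B_x$ onto the unit disc, with $z_x(x)=0$, compatibly with $\DD$. Around each cusp take the horodisc bounded by the horocycle of length $1$, identified with the unit disc by the usual local parameter. If $x$ lies inside the horocycle of length $1/2$, let $B_x$ be the disc of radius $1/2$ about $x$ in this parameter. Otherwise let $B_x$ be a hyperbolic disc about $x$ of small absolute radius. These charts have bounded distortion with respect to each other, and for fixed $x$ the discs $B_{\dia ax}$ have bounded overlap. On $B_x$ the measure $\omega_\infty$ has a potential with Lipschitz constant $O(1/V)$. By the mean value inequality, the sum of $|f|^2\,dx\,dy/(f,f)$ over the newforms has density $O(1)$ on $|z_x|\leq1/2$.

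\section{Six Preparatory Lemmas}

We begin with the lower bound in Theorem~\ref{main}.

\begin{lem}\label{gap}
If $p/(d\log 2d)$ exceeds an absolute constant, then $h\gg p^2/d$.
\end{lem}

\begin{proof}
Let $\lambda_v$ be the N\'eron local heights on $E$, and $d_v$ the local degrees of $k$. For a set $Z$ of $N$ multiples of $P$ put $\Lambda_v=N^{-2}\sum_{Q\neq Q'\in Z}\lambda_v(Q-Q')$, so that $\sum_vd_v\Lambda_v=0$. By \cite{Petsche}, \S3, we have $\Lambda_v\geq-\log^+|j_E|_v/12N$ at finite places, and the same bound with an error $O(N^{-1}\log 2N)$ at infinite places.

At a finite place with $|j_E|_v>1$, Tate's uniformization gives a homomorphism $r_v$ to $\R/\Z$ with $\lambda_v\geq\frac12B_2(r_v)\log|j_E|_v$, where $B_2$ is the periodic Bernoulli polynomial. Suppose that $r_v(P)=0$ at all such places. Then $\Lambda_v\geq0$ at all finite places, and the archimedean pigeonhole argument of \cite{HS} (see \cite{Petsche}, \S4) gives $p\ll d\log2d$.

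So $r_v(P)$ has order $p$ for some $v$. The uniformization is defined over an extension of $k_v$ of degree at most two, so $p$ divides $\mathrm{ord}_v(j_E)$, and $d_v\log|j_E|_v\geq p\log2$. Let $Z$ consist of the multiples of $P$ with $r_v\in[0,1/6]$. Then $N\geq p/6$ and $\Lambda_v\gg\log|j_E|_v$. Summing over all places gives $p/d\ll(h+\log p)/p$.
\end{proof}

For the rest of this section fix a subgroup $H\subseteq\DD$ of order $s\leq p/4$, with generator $b_0$, and put
\[
I_H=\{b_0^i:0\leq i<s/6\},\qquad s_*=\min(s,p/s).
\]
Thus $|I_H|\asymp s$, and no quotient of two elements of $I_H$ has order $2$ or $3$. Let $\sigma_x$ be the uniform probability measure on $|z_x|=1/2$, and let $\E(\phi)$ denote the Dirichlet integral of a function on $X(\C)$.

\begin{lem}\label{green}
We have $G_\infty(x,y)=\log^+|z_x(y)|^{-1}+O(1)$, where the first term is omitted if $y\notin B_x$. For $v=\infty$ and $v=p$,
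\begin{equation}\label{greensum}
\sum_{a\in I_H}G_v(x,\dia ay)\geq-O(\log p).
\end{equation}
\end{lem}

\begin{proof}
The case $v=p$ follows from (\ref{finitegreen}). Let $\phi$ have mean zero for the hyperbolic measure. On each chart $|\int\phi\,d\sigma_x|^2\ll\int_{B_x}(|\nabla\phi|^2+|\phi|^2)$. Averaging $\phi$ over the fibres of $j$ shows that $|\int\phi\,d\omega_\infty|^2\ll\E(\phi)/V$. Selberg's bound $\lambda_1\geq3/16$ and the bounded overlap of the charts now give
\begin{equation}\label{bessel}
\sum_{a\in\DD}\Big|\int\phi\,d(\sigma_{\dia ax}-\omega_\infty)\Big|^2\ll\E(\phi),
\end{equation}
and this no longer requires $\phi$ to have mean zero. By duality $\sigma_x-\omega_\infty$ has energy $O(1)$, and $\sum_a\chi(a)(\sigma_{\dia ax}-\omega_\infty)$ has energy $O(n)$ for each character $\chi$ of $\DD$. Put $\tilde G(x,y)=\iint G_\infty\,d\sigma_x\,d\sigma_y$. The Cauchy-Schwarz inequality yields $\tilde G\ll1$ and $\sum_a\chi(a)\tilde G(x,\dia ay)\ll1$. Expanding the indicator function of the progression $I_H$ in characters, we get $\sum_{a\in I_H}\tilde G(x,\dia ay)\ll\log p$. Finally, Jensen's formula in each variable gives
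\[
G_\infty(x,y)=\tilde G(x,y)+\log^+\frac1{2|z_x(y)|}+\int\log^+\frac1{2|z_y|}\,d\sigma_x+O(1/V),
\]
and the integral is nonnegative and bounded.
\end{proof}

\begin{lem}\label{theta}
For all $t\in\T$ we have $\bar\theta_t\bar F\lesssim\|t\|^2$. If $t=t_{I_H}$, then $-\bar P_t^3\lesssim sp^2$, and for all $x\in X(\bar\Q)$
\begin{equation}\label{selfheight}
\h(tx)=|I_H|\Big(\big(\tfrac16+o(1)\big)h(j(x))+O_\eps(p^{1+\eps})\Big).
\end{equation}
\end{lem}

\begin{proof}
The cusps have N\'eron-Tate height zero, and $|j|_v\leq 1$ on each skeleton. Hence
\[
\bar\theta_t\bar F=\frac2V\sum_f\frac{|t(f)|^2}{(f,f)}\int_{X(\C)}\log^+|j|\;|f|^2\,dx\,dy.
\]
At a cusp of width $w$ a newform has an expansion $w^{-1}\sum b_l\e(lz/w)$ with $|b_l|=|a_l(f)|$, and $\log^+|j|\ll y$ for $y\geq1$. This region contributes $\ll w\sum|a_l|^2l^{-2}e^{-2\pi l/w}\lesssim p$ to the integral. Outside these regions $j$ is bounded. The first assertion now follows from (\ref{petersson}).

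Let $t=t_{I_H}$ and $m=|I_H|$. A diamond operator without fixed points has trace $2$, and its graph is disjoint from $\Delta$. So $\theta_t=\vartheta F$ in $\mathrm{Pic}(X)\otimes\Q$, where $\vartheta=2gm+2m(m-1)\sim mV/6$. Write $\bar\theta_t=\vartheta\bar F+(\phi_v)$ with functions $\phi_v$, which are constant for $v\neq p,\infty$. Then $\sum_v\int\phi_v\,d\omega_v=\bar\theta_t\bar F\lesssim m$. The oscillation of $\phi_p$ is $O(\vartheta p^{-1}\log p)$. From $\bar\theta_t^2\geq0$ we get $\E(\phi_\infty)\ll\vartheta\,\bar\theta_t\bar F\lesssim m^2p^2$, so (\ref{bessel}) gives $|\int\phi_\infty\,d(\sigma_x-\omega_\infty)|\lesssim mp$. The curvature bounds on $B_x$ give $\phi_\infty(x)-\int\phi_\infty\,d\sigma_x\ll m^2$. This proves (\ref{selfheight}).

Since $\bar P_t=m\bar F_Y-\sum_{a\in I_H}\bar\Delta_a$, we have
\[
-\bar P_t^3=2m\,\bar\theta_t\bar F+\sum_{a\in I_H}\bar M_a^2+\sum_v\int\sum_{a\in I_H}G_v(x,\dia ay)\;c_1(\bar P_t)^2_v,
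\]
where $\bar M_a$ is the restriction of $\bar P_t$ to $\Delta_a\cong X$. Each $M_a$ has degree $\vartheta/m$, and $\sum_a\bar M_a=\bar\theta_t$. The Hodge index theorem gives $\bar M_a^2\leq2(\vartheta/m)\bar M_a\bar F$, so the middle sum is $\lesssim mp^2$. The measures $c_1(\bar P_t)_v^2$ are nonpositive of mass $-\vartheta$, so the last sum is at most $O(\vartheta\log p)$ by (\ref{greensum}).
\end{proof}

The next lemma is the only place where Kato's theorem is used. It provides an operator which is negative on rational points and nearly orthogonal to all Hecke operators of small degree.

\begin{lem}\label{operator}
There is $u\in\T$ with the following properties.
\begin{enumerate}
\item[(i)] $u\Pi=0$ and $\|u\|^2\lesssim s_*/s$.
\item[(ii)] $|\Tr(uT)|\lesssim pm$ whenever $T$ or $T^*$ equals $\dia aT_m$ with $m\leq g$.
\item[(iii)] $\h((1-\Pi)D)\lesssim-\dia{D,uD}$ for all $H$-invariant $D\in J(\Q)\otimes\Q$.
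\end{enumerate}
\end{lem}

\begin{proof}
Put $Q=p/4s$, $c_l=\sum_{r\mid l,\,r\leq Q}\mu(r)$, and $\alpha_q=\sum_{q\mid r,\,r\leq Q}\mu(r)/r\ll q^{-1}\log p$. Then $c_1=1$, and $c_l=0$ for $1<l\leq Q$. Also $c_l=\sum_{q\leq Q}\alpha_qR_q(l)$, where the Ramanujan sum $R_q(l)$ has modulus at most $\gcd(q,l)$. For a cusp form $f$ define
\[
\M(f)=-2\pi i\sum_{q\leq Q}\alpha_q\sum_{b\in(\Z/q)^\times}\int_{b/q}^{i\infty}f\,dz=\lim_{\eta\to0}\sum_l\frac{c_la_l(f)}{l}e^{-2\pi l\eta}.
\]
For a newform this equals
\begin{equation}\label{mollified}
L(f,1)\sum_{r\leq Q}\frac{\mu(r)}r\prod_{\ell\mid r}(a_\ell(f)-\chi_f(\ell)).
\end{equation}
Let $u_0(f)=g(\M(f)-1)/4\pi(f,f)$ and $u=u_0\Pi_H(1-\Pi)$. We verify (i)--(iii) for this element of $\T\otimes\R$. A close enough approximation in $(1-\Pi)\T$ then has the same properties. If $L(f,1)=0$ then $1\lesssim-u_0(f)$ by (\ref{petersson}), so (iii) follows from Kato's theorem.

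\medskip

{\em Proof of} (i). We first show that
\begin{equation}\label{normM}
|\M(f)|^2\lesssim(f,f)\quad\text{for every cusp form }f.
\end{equation}
Choose $\phi\in C_c^\infty(-1,1)$ with $\int\phi=1$, such that $\psi(\xi)=(\xi+i)\phi(\xi)$ has integral zero. We may integrate from $b/q$ along the ray $b/q+(\xi+i)y$ and average with the weight $\phi(\xi)$. Cut each ray at $y=1/pq$.

The upper parts contribute $-2\pi i\iint fK\,dx\,dy$ over $0\leq x\leq1$, where
\[
K(x,y)=\sum_{1/py\leq q\leq Q}\ \sum_{\gcd(b,q)=1}\frac{\alpha_q}{y}\,\psi\Big(\frac{x-b/q}y\Big).
\]
The $l$-th Fourier coefficient of $K$ in $x$ vanishes for $l=0$. Otherwise it is $\ll\tau(|l|)|\hat\psi(ly)|\log^2p$, with $\tau$ the divisor function. As $K=0$ for $y<p^{-2}$, we get $\iint|K|^2\lesssim1$. It remains to see that the support of $K$, taken modulo $\Z$, covers $X(\C)$ at most three times.

Let $z=x+iy$ and $\gamma z$ lie in the truncated cones at $b/q$ and $b'/q'$, where $\gamma\in\Gamma_1(p)$ has bottom row $(c,e)$, and put $w=cz+e$. Write $w(q'\gamma z-b')=q''z-b''$. Then $q''\equiv q'\pmod p$, so $q'y\leq|q''|y\leq\sqrt2\,q'y/|w|$, and $|w|\leq\sqrt2$. Next, $|cb+eq|\,y=|\mathrm{Im}((qz-b)\bar w)|\leq2qy$. Since $cb+eq\equiv q\pmod p$ and $3q<p$, this forces $cb+eq=q$. Thus $(c,e-1)$ is a multiple of $p(q,-b)$. As $|c|y\leq\sqrt2$ and $y\geq1/pq$, there are at most three possibilities. So the upper parts satisfy (\ref{normM}).

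For the lower parts choose $\gamma_b\in\mathrm{SL}_2(\Z)$ with first column $(b,q)$ and lower right entry $b^*$ divisible by $p$. Then $f|\gamma_b=\sum\beta_l\e(lz/p)$ does not depend on $b$. The matrix $\gamma_b^{-1}$ sends the cutting point to $-b^*/q-p/(q(\xi+i))$, whose imaginary part is at least $p/2q$. As $b^*/p$ runs over the units modulo $q$, the lower parts with denominator $q$ have sum
\[
\ll\sum_l|\beta_l|\,\frac pl\,|R_q(l)|\,e^{-\pi l/q}\lesssim(qm_q)^{1/2},\qquad m_q=\sum_l|\beta_l|^2\frac{p^2}{4\pi l}e^{-4\pi l/p}.
\]
Here $m_q$ is the mass of $|f|^2$ on the horodisc $y>1$ at this cusp. These horodiscs are disjoint for different $q$, and $\sum q\alpha_q^2\lesssim1$. This completes the proof of (\ref{normM}).

By (\ref{normM}) we have $\sum_f|\M(f)|^2/(f,f)\lesssim1$, so $\|u\|\leq\|u_0\|\lesssim1$. For a second bound, note that $|L(f,1)|\leq2|A(f)|$ with $A(f)=\sum a_l(f)l^{-1}e^{-2\pi l/\sqrt p}$, by the functional equation. The horodisc $y>1/p$ embeds in $X_0(p)$, so $|A(f)|^2\lesssim(f,f)/n$ on the forms of any one character. Hence $\sum|L(f,1)|^2\lesssim p$ for each character. By (\ref{mollified}), $|\M(f)|^2\lesssim Q|L(f,1)|^2$. Summing over the $n/s$ characters trivial on $H$ gives $\|u\|^2\lesssim Q/s\leq p/s^2$. This proves (i).

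\medskip

{\em Proof of} (ii). We have $a_m(f)=\chi_f(m)\overline{a_m(f)}$ for $p\nmid m$. So the traces in question, with $u_0$ in place of $u$, are twice the sums
\begin{equation}\label{traces}
\sum_fu_0(f)\chi_f(a)\overline{a_m(f)}\,a_p(f)^\delta=gm\,(\M-a_1)(U_p^\delta\Theta),
\end{equation}
where either $\delta=0$ and $m\leq g$, or $\delta=1$ and $m<p$. In the second case the Hecke operator has index $pm$. Here
\[
\Theta=\sum_f\frac{\chi_f(a)\overline{a_m(f)}}{4\pi m(f,f)}f=\sum_\gamma\frac{\e(m\gamma z)}{(cz+e)^2}
\]
is a Poincar\'e series of weight two (\cite{Rankin}, Ch.~5). The bottom rows $(c,e)$ are taken up to sign, with $c\geq0$, $p\mid c$ and $e\equiv\pm a\pmod p$, and one sums over $e$ first. The term $c=0$ contributes to (\ref{traces}) only if $\delta=0$, $a=1$ and $m>Q$, and then it gives $gc_m$. Averaging over $H$ reduces this to $\lesssim g/s\ll pm$. It therefore suffices to show that the terms $c>0$ contribute $\lesssim p^{\delta-1}$ to $(\M-a_1)(U_p^\delta\Theta)$.

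Detect the congruence on $e$ by additive characters and apply Weil's bound. The terms with a given $c$ then contribute $\ll l^{3/2}c^{-3/2}\tau(c)$ to the $l$-th Fourier coefficient. This settles the functional $a_1$.

The functional $\M\circ U_p^\delta$ integrates with weight $\alpha_q$ from the points $b/r$, where $r=qp^\delta$ and $b$ runs over the residues modulo $r$ prime to $q$. With a negligible error we restrict the integrals to $p^{-10}\leq y\leq p^{10}$, by the decay of cusp forms, and then the series to $c\leq p^{100}$, by Weil's bound. If $z_0,z_1$ are the ends of such a segment and $M=cb+er\neq0$, one term contributes
\[
\ll|\gamma z_0-\gamma z_1|\leq\frac{r}{c|M|}\min\Big(1,\frac{crp^{10}}{|M|}\Big).
\]

Suppose that $\delta=0$. Then $M\equiv\pm aq\pmod p$, and each pair $(c,M)$ occurs at most $\gcd(c,q)$ times. The total is $\lesssim p^{-1}\sum_{q\leq Q}|aq|^{-1}\lesssim p^{-1}$, where $|aq|$ denotes the least absolute residue modulo $p$.

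Suppose that $\delta=1$, and write $c=pc'$, $M=pM'$. Because of the congruence on $e$, each pair $(c',M')$ occurs at most $2\gcd(c',pq)$ times. So the terms with $M\neq0$ give $\lesssim\sum_q|\alpha_q|q/p\lesssim1$. If $M=0$, then $c=pq$ and $e=-b$. The term is then $\e(m\bar e/c)$, where $e\bar e\equiv1\pmod c$, times a bounded factor independent of $e$. These terms give $\ll\sum_q|\alpha_q|\gcd(q,m)\lesssim1$.
\end{proof}

\begin{lem}\label{nef}
There is an integer $\alpha_0$ with $p\leq \alpha_0\lesssim p$ such that the classes $\alpha_0F_Y\pm P_u$ and $\alpha_0F_Y+P_{\dia a}$, for $a\in\DD$, are nef on $Y$.
\end{lem}

\begin{proof}
By symmetry we may take $a=1$, and $P_1\cdot\Delta>0$. Let $C\subset Y_\C$ be an integral curve which is not a fibre. We must show that $|\Tr(t[C])|\lesssim p\deg C$ for $t=u$, and also for $t=1$ if $C\neq\Delta$. In both cases $\|t\|\lesssim1$.

If $\deg C\geq g$, then (\ref{weil}) and the adjunction formula give $\Tr([C][C]^*)\ll(\deg C)^2$, and the Cauchy-Schwarz inequality suffices. So assume that $\deg C<g$. The two families of elliptic curves over the normalization $\tilde C$ have monodromy groups of index at most $p^4$ in $\mathrm{SL}_2(\Z)$. Each fails to surject onto $\mathrm{SL}_2(\mathbb F_\ell)$ for only $O(\log p)$ primes $\ell$. Hence there is a prime $\ell$ with $5\leq\ell\lesssim1$ for which both are dense in $\mathrm{SL}_2(\Z_\ell)$.

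Let $S_m$ be the correspondence given by cyclic isogenies of degree $m$, let $S$ be $S_{\ell^2}$ or $S_{\ell^4}$, and put $C^a=\dia aC\dia a^{-1}$. The correspondences $S\circ C$ and $C^a\circ S$ are the images of smooth irreducible covers $Z_1$ and $Z_2$ of $\tilde C$.

\medskip

{\em Case 1: the images of $Z_1$ and $Z_2$ differ for all $a$ and both choices of $S$.} Let $\Gamma$ be the average of the $[C^a]$, so that $\Tr(t[C])=\Tr(t\Gamma)$. Then $\Gamma$ commutes with $\DD$. It can therefore connect two newforms only if they have the same character, and by \cite{Ribet} they must also be twists of one another. The twisting character is then of order at most two and unramified at $\ell$, so $\Gamma$ commutes with $S$ and $S^*$. Averaging $(S\circ C)\cdot(C^a\circ S)\geq0$ over $a$ and using (\ref{weil}), we get $\Tr(S^*S\,\Gamma\Gamma^*)\lesssim(\deg C)^2$. Up to diamond operators, $S_{\ell^2}^2=S_{\ell^4}+(\ell-1)S_{\ell^2}+\ell(\ell+1)$. So on each newform one of the two operators $S$ has an eigenvalue of modulus at least one. Thus $\Tr(\Gamma\Gamma^*)\lesssim(\deg C)^2$, and we again conclude by Cauchy-Schwarz.

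\medskip

{\em Case 2: the images agree for some $a$ and $S$.} First, $Z_1$ is birational to its image. Otherwise the fibre of $C$ over a generic point would contain two curves at some distance $r>0$ in the $\ell$-isogeny tree. By the monodromy, this finite fibre would contain, with each of its curves, all curves at distance $r$ from it. That is impossible in a tree. The same applies to $Z_2$, so $Z_1\cong Z_2$ over $Y$.

For a smooth curve mapping to $Y$, consider the points at which $\pi_1$ is not a cusp, and at which either $\pi_1$ is ramified or $\pi_2$ is a cusp. Let $\mathcal B$ be the finite set of values of $j\circ\pi_1$ at these points. Since $S$ is \'etale away from the cusps, $\mathcal B(Z_1)=\mathcal B(\tilde C)$, while $\mathcal B(Z_2)$ is the image of $\mathcal B(\tilde C)$ under $S$. A finite set of $j$-invariants stable under $S$ is empty. The same holds with the projections exchanged. So away from the cusps $\tilde C$ is finite \'etale over both factors. Hence $C$ comes from an element of the commensurator $\mathrm{GL}_2(\Q)^+$.

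The Bruhat decomposition at $p$ leaves two possibilities. The first is that $[C]\dia a=\dia a^{-1}[C]$ for all $a$. Then $\Tr(t[C])=\Tr(t\Pi[C])$. This vanishes for $t=u$. For $t=1$ it is $O(p\deg C)$, because $\Pi$ has rank $O(p)$ and $[C]$ has operator norm at most $\deg C$.

The second is that $C$ or its transpose is $\dia aS_{m'}U_p^i$ with $p\nmid m'$, where $m=m'p^i\leq\deg C$. We have $S_{m'}=\sum_{r^2\mid m'}\mu(r)\dia rT_{m'/r^2}$, so Lemma~\ref{operator}(ii) settles $t=u$. For $t=1$ we use $\Tr[C]=\deg C-C\cdot\Delta$. Each cusp contributes at most $\deg C$ to $C\cdot\Delta$. The other intersections are transversal on each branch. They come from triples $(E',P',\varphi)$, where $\varphi\notin\Z$ is an endomorphism of $E'$ of degree $m$ with $a\varphi P'=\pm P'$. The class number bound gives $\lesssim m$ pairs $(E',\varphi)$. Since $4m<p^2$, the map $\varphi$ is not scalar on $E'[p]$, so there are at most $2p$ choices of $P'$. Thus $C\cdot\Delta\lesssim p\deg C$.
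\end{proof}

Our last lemma concerns the lattice of sections of $NL$ having norm at most one at every finite place, equipped with the supremum norm at infinity. Here $N$ tends to infinity through sufficiently divisible integers.

\begin{lem}\label{minima}
Let $\bar L=\alpha\bar F_Y+\bar P_t$ with $L$ ample, and let $\lambda_1\leq\lambda_2\leq\cdots$ be the logarithms of the successive minima of this lattice. Then $\lambda_1\geq0$ and
\[
\liminf_N N^{-3}\sum_i\lambda_i\leq-\bar L^3/6.
\]
In particular $\bar L^3\leq0$.
\end{lem}

\begin{proof}
Given a nonzero section, choose roots of unity $\zeta,\zeta'$ such that it has no zero on $j^{-1}(\zeta)\times j^{-1}(\zeta')$. The $\bar L$-heights of these points have sum zero, so the product formula gives $\lambda_1\geq0$.

Write $\bar\theta=\bar\theta_1$. The difference $\bar\theta-2g\bar F$ is a bounded adelic function. By continuity we may therefore replace $\bar L$ by $\bar L+\delta\pi_2^*(\bar\theta-2g\bar F)$ with $\delta>0$ small. Put $\bar B=\pi_1^*\bar\theta$. For large $\xi_0$ the quadratic form $\xi_0\h(x)+\dia{x,ty}+\delta\h(y)$ is positive, so $\bar L+\xi_0\bar B$ is nef. For $0\leq\xi\leq\xi_0$ let $\bar M_\xi=\bar L+\xi\bar B+c$, where $c$ denotes a constant rescaling of the metric at infinity which raises heights by $c$. Take $c$ so large that all $\bar M_\xi$ are big, that $\lambda_i\leq cN$ for all $i$ and $N$, and that $2gc\geq\xi_0\bar\theta^2$.

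Let $\bar Z$ be an effective adelic divisor on a birational model of $Y$, of degree $e\geq0$ on the generic fibre of $\pi_1$. Then
\begin{equation}\label{movable}
\bar M_\xi\bar B\bar Z=(\bar L+\xi_0\bar B)\bar B\bar Z+\big(2gc-(\xi_0-\xi)\bar\theta^2\big)e\geq0.
\end{equation}
We use two theorems on arithmetic volumes, in their adelic forms (\cite{Moriwaki}; \cite{YZ}, \S5.2). By Fujita approximation \cite{Chen}, \cite{YuanII}, on some birational model $\bar M_\xi=\bar A+\bar Z$ with $\bar A$ nef, $\bar Z$ effective, and $\bar A^3$ as close as we wish to $\vol(\bar M_\xi)$. By Yuan's inequality \cite{Yuan}, $\vol(\bar A-\eta\bar B)\geq\bar A^3-3\eta\bar A^2\bar B$ for $\eta>0$. Now (\ref{movable}) gives $\bar M_\xi^2\bar B-\bar A^2\bar B=(\bar M_\xi+\bar A)\bar B\bar Z\geq0$. Therefore
\[
\vol(\bar M_{\xi-\eta})\geq\vol(\bar M_\xi)-3\eta\bar M_\xi^2\bar B.
\]
Start from $\vol(\bar M_{\xi_0})=\bar M_{\xi_0}^3$, descend to $\xi=0$ in steps of size $\eta$, and let $\eta\to0$. We obtain $\vol(\bar M_0)\geq\bar M_0^3=\bar L^3+3cL^2$. On the other hand, the lattice point estimate of \cite{GS} gives
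\[
\vol(\bar M_0)=\limsup 6N^{-3}\sum_i(cN-\lambda_i)=3cL^2-6\liminf N^{-3}\sum_i\lambda_i.\qedhere
\]
\end{proof}

\section{An Inequality for Pairs of Conjugate Points}

Both theorems will be deduced from the following proposition. Let $x\in X(\bar\Q)$ have degree $d\leq p/4$, with $j(x)\neq0,1728,\infty$, and let $D$ be its Galois orbit. Let $H\subseteq\DD$ be the stabilizer of $D$. It acts freely on $D$, so its order $s$ divides $d$.

\begin{prop}\label{pairs}
Let $I$ be either empty or $I_H$, and put
\[
S=\{(y,y')\in D\times D: y\neq\dia ay'\text{ for all }a\in I\},\qquad\Phi=\h(D)+\h(t_Ix)+d^2\log p.
\]
Let $\bar L=\alpha\bar F_Y+\bar P_t$ with $\alpha,\|t\|\leq p^3$, and let $\beta>0$ be such that $L-(\beta nd/s)F_Y$ is ample. Then
\begin{equation}\label{pairbound}
-\sum_{Q\in S}h_{\bar L}(Q)\;\leq\; C\Big(1+\beta d\,\Phi+\frac{s\,|\bar L^3|}{p\,\beta^2}\Big),
\end{equation}
where $C$ is an absolute constant.
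\end{prop}

\begin{proof}
We may assume that $\beta$ is rational. The diagonal action of $\DD$ produces $n'=n/s$ disjoint translates of $S$. They lie in $Z\times Z$, where $Z=\DD\cdot D$ has $n'd$ points. Blow up all points of these translates, with exceptional divisor $W$. The strict transforms of $Z\times X$ and $X\times Z$ have no common component, so $n'dF_Y-W$ is nef. It follows that $L-\beta W$ is ample. Put $\nu=\beta N$. For large $N$ the sections of $NL$ then surject onto the jets of order less than $\nu$ at all these points. Among the vectors realizing the successive minima we can thus choose a family whose matrix of jets is square and invertible.

We next let the points move. Write $D=\sum_{i\leq d/s}\sum_{a\in H}\dia ax_i$, and let $(x_i)$ range over $T=X^{d/s}$. This gives a family of divisors $\mathcal D$ on $X$, pulled back from $X/H$. On $\pi_1^*\mathcal D$ the divisor $\pi_2^*\mathcal D$ contains the pull-back $\sum_{a\in H}\Delta_a$ of the diagonal of $X/H$. So $\mathcal S=\pi_2^*\mathcal D-\sum_{a\in I}\Delta_a$ is an effective Cartier divisor on $\pi_1^*\mathcal D$. It is a local complete intersection in $Y\times T$, finite and flat over $T$. Generically it is a disjoint union of sections indexed by $S$. The norm to $T$ of the determinant of its normal bundle is
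\[
\mathcal N=\sum_{(y,y')\in S}\Big(\sum_{y''\in D}\big(\Delta(y,y'')+\Delta(y',y'')\big)-\sum_{a\in I}\Delta(y,\dia ay')\Big),
\]
where $\Delta(y,y'')$ is the pull-back of $\mathcal O(\Delta)$ under the indicated map $T\to Y$. We give it the metric of $\bar\Delta$.

Filter the bundle of jets along $\mathcal S$ by the symmetric powers of the conormal bundle. With $R=\nu(\nu+1)/2$ and $A=(\nu^3-\nu)/6$, its determinant is $RN\sum_{Q\in S}L(Q)-A\mathcal N$, plus $R$ times the determinant of the direct image of $\mathcal O_{\mathcal S}$. Evaluation on the sections embeds the last determinant in $\mathcal O_T$. Take one copy of $T$ for each translate of $S$. Our determinant of jets then becomes a regular section $\Psi$, defined over $\Q$, of the exterior sum on $T^{n'}$ of the bundles $RN\sum L(Q)-A\mathcal N$. It does not vanish at the point given by the translates of $D$. By the product formula,
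\begin{equation}\label{product}
n'\Big(RN\sum_{Q\in S}h_{\bar L}(Q)-A\,h_{\mathcal N}\Big)\geq-\sum_v\log\sup\|\Psi\|_v.
\end{equation}

To compute $h_{\mathcal N}$, note that $h_{\bar\Delta}(y,y')=2h(j(x))/V-\dia{y,y'}$ on $D\times D$, and that
\begin{equation}\label{offdiag}
\sum_{(y,y')\in S}\dia{y,t_Iy'}=|I|\,\h(D)-d\,\h(t_Ix).
\end{equation}
The terms in $h(j(x))$ have a nonnegative sum, and we find
\begin{equation}\label{normal}
h_{\mathcal N}\geq-2d\,\h(D)-d\,\h(t_Ix).
\end{equation}

It remains to bound $\Psi$. Fix a point of $T^{n'}(\C)$, and use the charts of Section~\ref{notation} centred at its coordinates and their diamond translates. Put $\rho=p^{-20}$. On polydiscs of radius $2\rho$ the bundles $\bar L$ and $\bar\Delta$ have trivializing sections whose norms have logarithm $O(p^{-10})$. Up to the resulting error, $\log\|\Psi\|$ is plurisubharmonic there. So its value at the centre is at most its mean on the torus of radius $\rho$.

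On that torus $\log\|\Psi\|$ is, with the same error, the sum of two expressions. The first is the logarithm of the modulus of the determinant of Taylor coefficients. By the inequalities of Cauchy and Hadamard, and since all $\lambda_i\geq0$, it is at most
\[
\sum_i\lambda_i+O\big(n'd^2R(Np^{-10}+\nu\log p)\big)+o(N^3).
\]
The second is $A$ times a signed sum of $O(n'd^3)$ terms $G_\infty(y,y')$. A diagonal term here means the limit of $G_\infty(y,y')+\log|z(y)-z(y')|$ as $y'\to y$. By Lemma~\ref{green} each term has mean $O(\log p)$. This includes the terms in which $y$ and $y'$ are distinct translates of the same variable. Such points can be close only near a fixed point, where the diamond operator is a rotation of order $2$ or $3$.

At a finite place, any point of $T^{n'}(\C_v)$ lies in a product of open unit discs on which $\|\Psi\|$ is the modulus of an analytic function. So $\|\Psi\|$ is bounded by its limit at the Gauss points of polydiscs of radius tending to one. In this limit the Taylor coefficients have modulus at most one. The terms $i_v$ in (\ref{finitegreen}) tend to zero. For translates of the same variable this holds because $\DD$ acts faithfully on the special fibre if $v\neq p$, and has order prime to $p$. So the places $v\neq p$ contribute nothing, and $v=p$ contributes $O(n'Ad^3)$.

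Insert these bounds and (\ref{normal}) in (\ref{product}), divide by $n'RN\sim n'\beta^2N^3/2$, and apply Lemma~\ref{minima}. This gives (\ref{pairbound}).
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{torsion}]
We may assume that $\eps\leq1$. The pair $(E,P)$ has a model over the field of definition of the corresponding point $x\in X(\bar\Q)$, so we may also assume that $d$ is the degree of $x$. Let $p>c\,d^{1+\eps}$ with $c$ large. Then $d\leq p^{1-\eps/2}$, and Lemma~\ref{gap} gives
\begin{equation}\label{lower}
h\gg p^2/d\geq p^{1+\eps/2}.
\end{equation}
This is the lower bound in (\ref{window}). It makes the error term in (\ref{selfheight}) negligible.

First apply Proposition~\ref{pairs} with $I$ empty and $\bar L=2\alpha_0\bar F_Y+\bar P_u$. By Lemmas~\ref{nef} and \ref{minima} both numbers $(2\alpha_0\bar F_Y\pm\bar P_u)^3$ are nonpositive. By (\ref{cube}) their sum is $-24\alpha_0\bar\theta_u\bar F$, the terms $\pm\bar P_u^3$ having cancelled. Lemmas~\ref{theta} and \ref{operator} therefore give $|\bar L^3|\lesssim ps_*/s$. Take $\beta=\kappa/d$ with $0<\kappa\leq1$, which is allowed since $n<\alpha_0$. Then (\ref{pairbound}) becomes
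\[
-\dia{D,uD}-C\kappa\,\h(D)\lesssim d^2h/p+\kappa^{-2}s_*d^2.
\]
For $a\neq1$ the lower bounds on the $G_v$ give $\dia{x,\dia ax}\leq2h/V+O(1)$. Also $\h(x)\ll h$, by (\ref{selfheight}) for the trivial group. Averaging over the squares in $\DD$ gives $\h(\Pi x)\ll h/p$, and so $\h(\Pi D)\ll d^2h/p$. Now use Lemma~\ref{operator}(iii), choosing $\kappa$ small with $\kappa^{-1}\lesssim1$. We conclude that
\begin{equation}\label{smalltrace}
\h(D)\lesssim d^2h/p+s_*d^2.
\end{equation}

We claim that
\begin{equation}\label{alternative}
h\lesssim d^3/p+d\sqrt p.
\end{equation}
If $\h(D)>dh/18$, then (\ref{smalltrace}) gives $h\lesssim s_*d\leq d\sqrt p$. So suppose that $\h(D)\leq dh/18$. Apply Proposition~\ref{pairs} again, now with $I=I_H$, $m=|I|$, and
\[
\bar L=\frac{mp^2}{100d}\,\bar F_Y+\bar P_{t_I}.
\]
By (\ref{offdiag}) and (\ref{selfheight}),
\[
\sum_{Q\in S}h_{\bar L}(Q)\leq m\Big(\h(D)+\big(\tfrac1{25}-\tfrac16+o(1)\big)dh\Big)\leq-\frac{mdh}{18}.
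\]
By (\ref{cube}) and Lemma~\ref{theta} we have $|\bar L^3|\lesssim sp^2$, since $m\leq d$. Put $\Phi'=\Phi+d^2h/p$ and $\beta=\kappa mh/\Phi'$, where $\kappa$ is now a small absolute constant. Then $\beta nd/s\leq\kappa mp^2/d$. Since $\alpha_0=o(p^2/d)$, Lemma~\ref{nef} shows that the ampleness hypothesis holds. The first two terms on the right of (\ref{pairbound}) are absorbed by the left side, and we are left with
\[
sdh^3\lesssim p\,\Phi'^2\lesssim p\,\big(d^2h/p+s_*d^2+sh\big)^2.
\]
If the first term in the bracket is the largest, then $h\lesssim d^3/p$. If the second is, then $h^3\lesssim ps_*d^3\leq p^{3/2}d^3$. If the third is, then $h\lesssim sp/d\leq p$, contrary to (\ref{lower}). This proves (\ref{alternative}).

Comparing (\ref{alternative}) with (\ref{lower}) shows that $p^{3/2}\lesssim d^2$. Hence $d\sqrt p\lesssim d^3/p$, and (\ref{alternative}) gives the upper bound in (\ref{window}). This proves Theorem~\ref{main}, and the inequality $p^{3/2}\lesssim d^2$ proves Theorem~\ref{torsion}(b). Finally, for $c$ large, (\ref{lower}) gives $h>d$, while $h\lesssim d^3/p\leq d^2p^{-\eps/2}$ gives $h<d^2$. This proves Theorem~\ref{torsion}(a).
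\end{proof}

\begin{thebibliography}{99}

\bibitem{BP} Yu. Bilu and P. Parent, {\em Serre's uniformity problem in the split Cartan case}, Ann. of Math. {\bf 173} (2011).

\bibitem{Bost} J.-B. Bost, {\em P\'eriodes et isog\'enies des vari\'et\'es ab\'eliennes sur les corps de nombres}, Ast\'erisque {\bf 237} (1996).

\bibitem{Chen} H. Chen, {\em Arithmetic Fujita approximation}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 43} (2010).

\bibitem{David} S. David, {\em Points de petite hauteur sur les courbes elliptiques}, J. Number Theory {\bf 64} (1997).

\bibitem{DKSS} M. Derickx, S. Kamienny, W. Stein and M. Stoll, {\em Torsion points on elliptic curves over number fields of small degree}, Algebra Number Theory {\bf 17} (2023).

\bibitem{DS} M. Derickx and M. Stoll, {\em Prime order torsion on elliptic curves over number fields. Part I: Asymptotics}, arXiv:2505.14109.

\bibitem{Edixhoven} B. Edixhoven, {\em Special points on the product of two modular curves}, Compositio Math. {\bf 114} (1998).

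\bibitem{GS} H. Gillet and C. Soul\'e, {\em On the number of lattice points in convex symmetric bodies and their duals}, Israel J. Math. {\bf 74} (1991).

\bibitem{Gubler} W. Gubler, {\em Non-archimedean canonical measures on abelian varieties}, Compositio Math. {\bf 146} (2010).

\bibitem{HS} M. Hindry and J. H. Silverman, {\em Sur le nombre de points de torsion rationnels sur une courbe elliptique}, C. R. Acad. Sci. Paris {\bf 329} (1999).

\bibitem{HL} J. Hoffstein and P. Lockhart, {\em Coefficients of Maass forms and the Siegel zero}, Ann. of Math. {\bf 140} (1994).

\bibitem{Kato} K. Kato, {\em $p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque {\bf 295} (2004).

\bibitem{KM} N. Katz and B. Mazur, {\em Arithmetic Moduli of Elliptic Curves}, Princeton Univ. Press, 1985.

\bibitem{Masser} D. Masser, {\em Counting points of small height on elliptic curves}, Bull. Soc. Math. France {\bf 117} (1989).

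\bibitem{Merel} L. Merel, {\em Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. {\bf 124} (1996).

\bibitem{Moriwaki} A. Moriwaki, {\em Adelic divisors on arithmetic varieties}, Mem. Amer. Math. Soc. {\bf 242} (2016).

\bibitem{Mumford} D. Mumford, {\em A remark on Mordell's conjecture}, Amer. J. Math. {\bf 87} (1965).

\bibitem{Parent} P. Parent, {\em Heights on squares of modular curves}, Algebra Number Theory {\bf 12} (2018).

\bibitem{Petsche} C. Petsche, {\em Small rational points on elliptic curves over number fields}, New York J. Math. {\bf 12} (2006); arXiv:math/0508160.

\bibitem{Rankin} R. A. Rankin, {\em Modular Forms and Functions}, Cambridge Univ. Press, 1977.

\bibitem{Ribet} K. Ribet, {\em Twists of modular forms and endomorphisms of abelian varieties}, Math. Ann. {\bf 253} (1980).

\bibitem{VanderKam} J. VanderKam, {\em Linear independence of Hecke operators in the homology of $X_0(N)$}, J. London Math. Soc. {\bf 61} (2000).

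\bibitem{Vojta} P. Vojta, {\em Siegel's theorem in the compact case}, Ann. of Math. {\bf 133} (1991).

\bibitem{Yap} J. W. Yap, {\em A new proof of Merel's uniform boundedness theorem}, arXiv:2611.39721.

\bibitem{Yuan} X. Yuan, {\em Big line bundles over arithmetic varieties}, Invent. Math. {\bf 173} (2008).

\bibitem{YuanII} X. Yuan, {\em On volumes of arithmetic line bundles}, Compositio Math. {\bf 145} (2009).

\bibitem{YZ} X. Yuan and S. Zhang, {\em Adelic line bundles on quasi-projective varieties}, arXiv:2105.13587.

\bibitem{ZhangII} S. Zhang, {\em Admissible pairing on a curve}, Invent. Math. {\bf 112} (1993).

\bibitem{Zhang} S. Zhang, {\em Small points and adelic metrics}, J. Algebraic Geom. {\bf 4} (1995).

\end{thebibliography}

\end{document}
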